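# Node-private graphon estimation in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borgs, Chayes and Smith asked whether a sparse graphon can be estimated consistently, under node differential privacy, in polynomial time. This was known only for a bounded number $k$ of blocks, through an algorithm running in time $n^{\mathrm{poly}(k)}$. We give algorithms whose running time is a fixed polynomial in $n$ for all $k$, under both pure and approximate privacy.

Under $(\varepsilon,\delta)$-privacy with constant $\varepsilon$ and expected degrees at most $d$, the squared error is a constant times the approximation and sampling errors, plus $\tilde O(k/d+k^3/n^2)$. The first term is the best rate known for non-private polynomial-time estimators. The second replaces the term $k^2\log n/n$ of earlier private estimators, including the exponential-time ones. We also prove that $\varepsilon n\approx k^{3/2}$ is the threshold for an oracle inequality of this kind. The main tool is a spectral embedding that is stable under rewiring any vertex of any graph.

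## 1. Introduction

### 1.1 The problem

A *graphon* is a symmetric measurable function $W:[0,1]^2\to[0,1]$. Given $\rho\in(0,1]$, draw $\xi_1,\dots,\xi_n$ independently and uniformly from $[0,1]$. Put $Q_{ij}=\rho W(\xi_i,\xi_j)$ for $i\ne j$, and $Q_{ii}=0$. The graph $G_n(\rho W)$ contains each edge $ij$ independently with probability $Q_{ij}$.

We write $A$ for its adjacency matrix and $d=\rho n$. We assume $d\ge1$ and treat the upper bound $\rho$ on the edge probabilities as known.

The *risk* of an estimator $\hat W$ is $\mathbb E\,\delta_2(\hat W,W)^2$, where $\delta_2$ is the $L_2$ distance minimized over measure-preserving relabellings. We identify matrices with step functions.

Two graphs on $[n]$ are *neighbours* if they differ only in edges at one vertex. An algorithm $\mathcal A$ is *$(\varepsilon,\delta)$-node-private* if
$$\Pr[\mathcal A(G)\in S]\le e^\varepsilon\Pr[\mathcal A(G')\in S]+\delta$$
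for all neighbours $G,G'$ and all events $S$. The case $\delta=0$ is *pure* privacy. Throughout, $0<\varepsilon\le1$.

Two error terms are present even without privacy.

- The *approximation error* $\eta_k(W)$ is the infimum of $\|W-W_{\mathcal P}\|_2$ over partitions $\mathcal P$ of $[0,1]$ into sets of measure at least $1/k$. Here $W_{\mathcal P}$ is the block average of $W$. This is at most the equal-block oracle error of [BCS15], and it tends to $0$ as $k\to\infty$.
- The *sampling error* is defined by $s_n(W)^2=\mathbb E\,\delta_2(Q/\rho,W)^2$.

By [BCS15, Appendices D and E] or [KTV17],
$$s_n^2\lesssim\eta_k^2+\sqrt{k/n}.\tag{1}$$
If $W$ is $\alpha$-Hölder with $\alpha\le1$, then $\eta_k^2=O(k^{-2\alpha})$ and $s_n^2=O(n^{-\alpha})$.

### 1.2 Previous results

Borgs, Chayes and Smith [BCS15] gave the first consistent node-private estimator. It takes exponential time, and they left polynomial time open. The best later bounds, both under pure privacy, are as follows. The table omits approximation and sampling errors.

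| Source | Risk | Time |
|---|---|---|
| Borgs, Chayes, Smith, Zadik [BCSZ18] | $\frac{\log k}{d}+\frac{k^2}{nd}+\frac{k^2\log n}{\varepsilon n}+\frac1{(\varepsilon d)^2}$ | exponential in $n$ |
| Chen, Ding, d'Orsi, Hua, Liu, Steurer [CDO+24] | $\frac kd+\frac{k^2\log n}{\varepsilon n}$ | $n^{\mathrm{poly}(k)}$ |

Consistency for a general graphon requires $k\to\infty$, so neither result gives a consistent polynomial-time estimator. Chen et al. also show that pure privacy requires $\varepsilon n\gtrsim k^2$ for small constant error. Recent work on node-private community recovery [KZ26, MDFL26, MKLZ26] concerns releasing vertex labels, for which consistency requires $\varepsilon\to\infty$.

Without privacy, the best known polynomial-time rates for estimating $Q/\rho$ are $k/d$ for block models and $d^{-2\alpha/(2\alpha+1)}$ for Hölder graphons [Xu18]. Luo and Gao [LG24] give low-degree evidence that the block-model rate cannot be improved in a wide range of parameters.

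### 1.3 New results

Write $L=\log n$ and $\ell=\log(n/\delta)$. The notation $\lesssim$ hides absolute constants. "Polynomial time" means $n^{O(1)}$, with an exponent independent of all parameters.

**Theorem 1.** For every $k$ and every $\delta\in(0,1)$ there are polynomial-time $(\varepsilon,\delta)$-node-private algorithms that output a graphon with $O(k)$ blocks and satisfy, for every $W$,
$$\text{(a)}\qquad \mathbb E\,\delta_2(\hat W,W)^2\lesssim \eta_k^2+s_n^2+L^9\ell^3\frac{k}{\varepsilon^4d}+L^5\ell\,\frac{k^3}{(\varepsilon n)^2},$$
$$\text{(b)}\qquad \mathbb E\,\delta_2(\hat W,W)^2\lesssim \eta_k^2+\sqrt{\frac{k}{\varepsilon n}}+L^9\ell^3\frac{k}{\varepsilon d}+L^5\ell\,\frac{k^3}{(\varepsilon n)^2},$$
respectively.

**Theorem 2.** For every $k$ there is a polynomial-time, purely $\varepsilon$-node-private algorithm that outputs a graphon with $O(k)$ blocks and satisfies, for every $W$,
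$$\mathbb E\,\delta_2(\hat W,W)^2\lesssim\eta_k^2+\frac kd+\frac{k^4}{(\varepsilon^2n)^{1/9}}.$$

**Theorem 3.** There are absolute constants $c,k_0>0$ such that the following holds. Let $k\ge k_0$, $n\ge10k\log k$ and $\delta\le n^{-3}$. For every $\rho$ and every $(\varepsilon,\delta)$-node-private estimator:

(a) some graphon with $k$ equal blocks has risk at least
$$c\min\Big\{1,\ \frac kd\cdot\frac{k^3}{(\varepsilon n)^2}\Big\};$$

(b) for each integer $1\le t\le n$, some graphon with $\eta_k^2\le1/t$ has risk at least
$$c\min\Big\{1,\ \frac{k^3}{t(\varepsilon n)^2}\Big\}-\frac1t.$$

These results have four consequences. In the second and third, $\varepsilon$ is constant and $\delta=n^{-O(1)}$.

1. **The question of [BCS15] has a positive answer under pure privacy.** Let $k$ grow slowly in Theorem 2. The estimator is then consistent for every graphon whenever $d\to\infty$ and $\varepsilon^2n\to\infty$. For constant $\varepsilon$ and $k,d\le n^{1/36}$, its risk is $O(\eta_k^2+k/d)$.

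2. **For Hölder graphons, we match the known non-private polynomial-time rate up to logarithms.** Taking $k=\lceil\min\{d^{1/(2\alpha+1)},\sqrt n\}\rceil$ in Theorem 1(a) gives risk
$$\tilde O\big(d^{-2\alpha/(2\alpha+1)}+n^{-\alpha}\big).$$
This is the rate of [Xu18] plus the sampling error. Earlier private bounds are never better than $n^{-\alpha/(\alpha+1)}$. For dense Lipschitz graphons we obtain $\tilde O(n^{-2/3})$ in polynomial time, where $\tilde O(n^{-1/2})$ was known in exponential time.

3. **For block models, we attain the non-private minimax rate in a larger range.** For $k\ge2$ blocks of comparable size, the risk is $O(\sqrt{k/n})$ when $d\ge\sqrt{kn}\,\mathrm{polylog}\,n$ and $k\le n^{3/5}/\mathrm{polylog}\,n$. This is optimal even without privacy [KTV17]. The earlier private bounds require $k\lesssim n^{1/3}$.

4. **The threshold is $\varepsilon n=\tilde\Theta(k^{3/2})$.** Take $\rho=1$ and $\delta=n^{-3}$. Theorem 1(b) gives risk $O(\eta_k^2)+o(1)$ once $\varepsilon n\ge k^{3/2}\mathrm{polylog}\,n$. Conversely, suppose the risk is at most $C\eta_k^2+c/2$ for all $W$, with $C$ constant. Theorem 3(b) with $t=\lceil4(C+1)/c\rceil$ then forces $\varepsilon n\ge k^{3/2}/\sqrt t$.

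Some gaps remain. The last term of Theorem 2 is not optimal, and we do not attain the pure-privacy term $k^2\log n/(\varepsilon n)$ in polynomial time. For small $\varepsilon$, Theorem 1 loses a factor $1/\varepsilon$ on $k/d$. We have not optimized the logarithms or the exponent of the running time.

### 1.4 Method

Earlier estimators sample a $k\times k$ matrix from a distribution that is invariant under permuting the blocks, and hence highly multimodal. We instead break the symmetry by releasing $O(\log n)$ noisy random vectors from the leading eigenspace of the graph. Each vertex sums these vectors over its neighbours and obtains a secret low-dimensional position. We cluster the positions privately and release the edge densities between clusters.

The difficulty is that one vertex can change the leading eigenspace drastically. We therefore reweight the vertices by a convex program whose optimality conditions cap every leverage score. The Hessian of its objective dominates the squared derivative of a soft spectral projector. Stability of the optimal value thus implies stability of the projector, with no assumption on eigengaps, coherence or degrees.

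We build on several known ideas:

- reweighting to reduce leverage [CLM+15], and the link between coherence and private PCA [HR13, dON25];
- per-vertex secret outputs, as in joint privacy [KPRU14];
- greedy clustering by increasing radius [MP03, JNN21];
- flow-based Lipschitz extensions [KNRS13] and nuclear-norm oracle inequalities [KLT11];
- fingerprinting and score attacks [BUV14, CWZ23], and lower bounds from random block matrices [KTV17].

## 2. Preliminaries

We write $\|\cdot\|$ for the Euclidean or operator norm, and $\|\cdot\|_F$, $\|\cdot\|_*$ for the Frobenius and nuclear norms. We may assume that $n$ exceeds an absolute constant.

Algorithms use real arithmetic and exact sampling from Gaussian and finite distributions. Our two convex programs are strongly convex and can be solved to any inverse-polynomial accuracy in polynomial time. Such errors affect only constants, so we work with exact minimizers.

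We use three published facts.

**(F1)** [LLV17] Condition on $Q$. With probability at least $1-1/n$, the following holds. If the edges at any set of at most $10n/d$ vertices are deleted, and the resulting graph $A^\circ$ has maximum degree $d'$, then $\|A^\circ-Q\|\lesssim\sqrt d+\sqrt{d'}$.

**(F2)** [MT07] Given $M$ candidates whose scores have sensitivity 1, the *exponential mechanism* selects one with probability proportional to $\exp(\varepsilon_0\,\mathrm{score}/2)$. It is $\varepsilon_0$-private. With probability at least $1-\beta$, the selected score is within $2\log(M/\beta)/\varepsilon_0$ of the maximum.

**(F3)** [BS16] Fix two inputs, and suppose a transcript is generated in steps. Given any common prefix, suppose each step has one of two types:

- a Gaussian with covariance $u^2b^2I$ whose two means are at distance at most $b$, at cost $1/(2u^2)$;
- an $\varepsilon_0$-private step, at cost $\varepsilon_0^2/2$.

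If the total cost is at most $\zeta$, the two transcript laws are $(\zeta+2\sqrt{\zeta\log(1/\delta)},\delta)$-indistinguishable.

**The comparison block model.** Fix an admissible partition with $\|W-W_{\mathcal P}\|_2^2\le\eta_k^2+1/n$. It divides the vertices into at most $k$ *blocks* $V_b$, with indicator vectors $\mathbf 1_b$. Put
$$(Q_0)_{ij}=\rho W_{\mathcal P}(\xi_i,\xi_j),\qquad E=Q-Q_0,\qquad N=A-Q.$$
Thus $A=Q_0+E+N$, the matrix $Q_0$ has rank at most $k$, and
$$\mathbb E\|E\|_F^2\lesssim d^2(\eta_k^2+1/n).\tag{2}$$

For a suitable absolute constant $C_0\ge1$, call the sample *regular* if

- (R1) every block has at least $n/(2k)$ vertices;
- (R2) $\|N\|\le C_0\sqrt d$;
- (R3) every degree is at most $2d$.

If $d\ge20kL$, Chernoff bounds and (F1) show that the sample is regular with probability $1-O(1/n)$.

## 3. A node-stable spectral embedding

**Proposition 4.** Given $k$ and $d$, there is a deterministic polynomial-time map from graphs $A$ to matrices $F=F(A)$ with $n$ rows such that:

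(a) for every graph, $\|F\|\le1$ and every row of $F$ has squared norm $\lesssim kL^3/n$;

(b) for all neighbours $A,A'$, we have $\|F(A)-F(A')\|_F^2\lesssim kL^5/n$;

(c) under (R1) and (R2), every orthogonal projector $R$ satisfies
$$\|RQ_0\|_F^2\lesssim\|RQ_0F\|_F^2+\mathcal E_0,\qquad\text{where }\mathcal E_0=\|E\|_F^2+kd.$$

Part (c) implies that a clustering which is good for the rows of $Q_0F$ is also good for the rows of $Q_0$.

### 3.1 Construction

Let $f$ be the even function equal to $0$ on $[0,1]$, to $3(t-1)^2-2(t-1)^3$ on $[1,2]$, and to $1$ on $[2,\infty)$. It is $C^1$, with $|f'|\le3/2$. Let $\varphi(t)=\int_0^{|t|}f(s)\,ds/s$. Then $\varphi$ is 1-Lipschitz and $t\varphi'(t)=f(t)$.

Put $\kappa=8kL/n$ and fix a scale $\lambda\ge2C_0\sqrt d$. For $x\in\mathbb R^n$ define
$$D=\mathrm{diag}(e^{-x_j}),\qquad X=DAD/\lambda,\qquad P=f(X),$$
$$\Phi(x)=\operatorname{tr}\varphi(X),\qquad J_A(x)=\Phi(x)+\kappa\|x\|^2.$$
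Note that $0\preceq P\preceq I$.

**Lemma 5.** Along any line $x+tv$, with dots denoting derivatives in $t$,
$$\dot\Phi=-2\sum_jv_jP_{jj},\qquad \|\dot P\|_F^2\le\tfrac72\,\ddot\Phi,\qquad\|\dot P\|_F\le7\|v\|.$$
In particular, $\Phi$ is convex and is nonincreasing in each coordinate.

*Proof.* Let $V=\mathrm{diag}(v)$. Then $\dot X=-(VX+XV)$, so
$$\dot\Phi=\operatorname{tr}(\varphi'(X)\dot X)=-2\operatorname{tr}(VP).$$
Work in an orthonormal eigenbasis of $X$, with eigenvalues $\mu_a$. The Daleckii–Krein formula for the derivative of a matrix function [Bha97, Chapter V] gives $\dot P_{ab}=-h_{ab}V_{ab}$, where
$$h_{ab}=\frac{f(\mu_a)-f(\mu_b)}{\mu_a-\mu_b}\,(\mu_a+\mu_b).$$
The quotient is read as $f'(\mu_a)$ when $\mu_a=\mu_b$.

Since $f(t)$ is nondecreasing in $t^2$, we have $h_{ab}\ge0$. Suppose $|\mu_a|>|\mu_b|$. If $|\mu_b|\ge2$, then $h_{ab}=0$. Otherwise
$$h_{ab}\le\big(f(\mu_a)-f(\mu_b)\big)\Big(1+\frac{2|\mu_b|}{|\mu_a|-|\mu_b|}\Big)\le1+4\cdot\tfrac32=7.$$
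The case $|\mu_a|=|\mu_b|$ follows by continuity. Finally, $\ddot\Phi=2\sum h_{ab}V_{ab}^2$ and $\|\dot P\|_F^2=\sum h_{ab}^2V_{ab}^2$. ∎

Thus $J_A$ is strongly convex. At its minimizer, $P_{jj}=\kappa x_j$, so $x\ge0$. Since $f(t)\le t^2$, we also have $\kappa x_j\le(X^2)_{jj}\le ne^{-2x_j}$. As $\kappa\ge1/n$, the minimizer satisfies
$$0\le x_j\le L,\qquad P_{jj}=\kappa x_j\le\kappa L.\tag{3}$$

Use the scales $\lambda_s=2^{s+1}C_0\sqrt d$ for $0\le s\le S=\lceil\log_2n\rceil$. Let $F_s=DP$, evaluated at the minimizer for scale $\lambda_s$. Define $F$ by truncating at 1 the singular values of the concatenation $[F_0,\dots,F_S]$.

With $\Sigma=\sum_sF_sF_s^\top$, we have $FF^\top=\min(\Sigma,1)$ as a matrix function. The function $\psi(t)=t/(1+t)$ is operator monotone, and $\|F_s\|\le1$. Hence
$$\tfrac12F_sF_s^\top\preceq\psi(F_sF_s^\top)\preceq\psi(\Sigma)\preceq FF^\top\preceq\Sigma.\tag{4}$$
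By (3), $\Sigma_{jj}\lesssim\kappa L^2$. This proves Proposition 4(a).

### 3.2 Stability

Fix a scale. Let $A,A'$ differ at vertex $i$, and let $x,x'$ be their minimizers. We find one point that nearly minimizes both objectives.

Let $y$ be $x'$ with coordinate $i$ raised to $3L$. By monotonicity,
$$J_{A'}(y)\le\min J_{A'}+9\kappa L^2.$$
At $y$, the matrices $X_A$ and $X_{A'}$ differ only in row and column $i$, by entries of size at most $n^{-3}$. Their difference has nuclear norm at most $2n^{-5/2}\le\kappa$. Lidskii's inequality and the Lipschitz property of $\varphi$ give $|J_A(y)-J_{A'}(y)|\le\kappa$. Therefore
$$\min J_A\le J_A(y)\le\min J_{A'}+10\kappa L^2.$$
By symmetry, the two minima differ by at most $10\kappa L^2$. So $y$ is within $20\kappa L^2$ of optimal for both objectives.

Put $v=y-x$. Taylor's formula along $x+tv$, for the graph $A$, gives
$$\int_0^1(1-t)\ddot\Phi\,dt+\kappa\|v\|^2=J_A(y)-J_A(x)\le20\kappa L^2.$$
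Hence $\|v\|\lesssim L$. Split $\int_0^1\|\dot P\|_F\,dt$ at $1-1/n$, and apply Cauchy–Schwarz and Lemma 5:
$$\|P_A(y)-P_A(x)\|_F\le\Big(L\int_0^1(1-t)\|\dot P\|_F^2\,dt\Big)^{1/2}+\frac{7\|v\|}n\lesssim\sqrt{\kappa L^3}.$$
The same bounds hold for $A'$ and $x'$.

A Lipschitz function of symmetric matrices is Lipschitz in Frobenius norm with the same constant, so $\|P_A(y)-P_{A'}(y)\|_F\le3n^{-5/2}$. Writing $D,P$ and $D',P'$ for the matrices at the two minimizers, we conclude that
$$\|x-x'\|^2\lesssim L^2,\qquad\|P-P'\|_F^2\lesssim\kappa L^3.$$
By (3),
$$\|(D-D')P\|_F^2\le\sum_j(x_j-x_j')^2P_{jj}\lesssim\kappa L^3.$$
Thus $\|DP-D'P'\|_F^2\lesssim\kappa L^3$ at each of the $O(L)$ scales.

Truncating singular values is the Frobenius projection onto the operator-norm unit ball, so it is nonexpansive. This proves Proposition 4(b).

### 3.3 The embedding preserves the signal

Let $\nu_M(t)$ be the number of singular values of $M$ exceeding $t$. Weyl's inequality says that
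$$\nu_{M+M'}(t+t')\le\nu_M(t)+\nu_{M'}(t').$$

Fix $\lambda=\lambda_s$ and its minimizer $x$. Let $Z=\{j:x_j>1\}$. Call a block *bad* if more than half of it lies in $Z$, and *good* otherwise. Let $\beta_s$ be the number of bad blocks.

**Lemma 6.** $\beta_s\lesssim\mathcal E_0/(L\lambda_s^2)$.

*Proof.* Let $U$ be the projector onto the eigenvectors of $X$ whose eigenvalues exceed 1 in absolute value. Then $P\preceq U$. Since $\|N\|\le\lambda/2$ and $\|D\|\le1$,
$$\operatorname{rank}U\le k+\nu_E(\lambda/2)\le k+4\|E\|_F^2/\lambda^2.$$
Write $U=XY$ with $\|Y\|\le1$ and $\operatorname{rank}Y=\operatorname{rank}U$. Let $\Pi_D$ project onto the span of the vectors $D\mathbf 1_b$. Since $(I-\Pi_D)DQ_0=0$,
$$\|(I-\Pi_D)U\|_F^2\le\frac{\|D(E+N)DY\|_F^2}{\lambda^2}\lesssim\frac{\|E\|_F^2+d\operatorname{rank}U}{\lambda^2}\lesssim\frac{\mathcal E_0}{\lambda^2}.$$

Let $I_Z$ be the coordinate projector onto $Z$. Within each block, the vertices of $Z$ have the smallest weights. Hence
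$$\|I_Z\Pi_D\|_F^2=\sum_b\frac{\sum_{j\in Z\cap V_b}e^{-2x_j}}{\sum_{j\in V_b}e^{-2x_j}}\le\sum_b\frac{|Z\cap V_b|}{|V_b|}\le\frac{2k|Z|}n.$$
Combining these bounds with (3) gives
$$\kappa|Z|\le\sum_{j\in Z}P_{jj}\le\|I_ZU\|_F^2\le\frac{4k|Z|}n+O\Big(\frac{\mathcal E_0}{\lambda^2}\Big).$$
Since $4k/n\le\kappa/2$, we get $|Z|\lesssim\mathcal E_0/(\kappa\lambda^2)$. Finally, $\beta_s\le4k|Z|/n$. ∎

On good blocks the reweighting can be undone by a bounded operator. Put
$$T=\sum_{b\text{ good}}\frac{\mathbf 1_b(D\mathbf 1_b)^\top}{\|D\mathbf 1_b\|^2}.$$
Then $\|T\|\le\sqrt2\,e<4$. Both $Q_0-TDQ_0$ and its transpose $Q_0-Q_0DT^\top$ have rank at most $\beta_s$.

Replace $RQ_0$ by $RQ_0DT^\top$, split $D=DP+D(I-P)$, and replace $Q_0$ by $TDQ_0$ in the second term. Up to a matrix of rank at most $2\beta_s$, this shows that $RQ_0$ equals
$$RQ_0F_sT^\top+RT\,DQ_0D\,(I-P)T^\top.$$
Now $DQ_0D=\lambda X-DND-DED$, where $\|\lambda X(I-P)\|\le2\lambda$ and $\|DND\|\le\lambda/2$. Weyl's inequality and (4) give
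$$\nu_{RQ_0}(60\lambda_s)\le2\beta_s+\nu_{RQ_0F}(\lambda_s/\sqrt2)+\nu_E(\lambda_s),\tag{5}$$
where $60=4+16(2+\frac12+1)$.

The matrix $RQ_0$ has rank at most $k$ and norm at most $n\le\lambda_S$. Grouping its singular values dyadically gives
$$\|RQ_0\|_F^2\lesssim k\lambda_0^2+\sum_{s=0}^S\lambda_s^2\,\nu_{RQ_0}(60\lambda_s).$$
Every matrix $M$ satisfies $\sum_s\lambda_s^2\nu_M(\lambda_s)\le\frac43\|M\|_F^2$. Lemma 6 gives $\sum_s\lambda_s^2\beta_s\lesssim\mathcal E_0$. Inserting (5) proves Proposition 4(c). ∎

## 4. Proof of Theorem 1

### 4.1 The algorithm

Choose a large absolute constant $C_1$, and then a small absolute constant $c_1$. Put
$$u=C_1\sqrt{L\ell}/\varepsilon,\qquad m=\lceil C_1L\rceil,\qquad\Lambda=L^9\ell^3/\varepsilon^4,\qquad n_0=n/(16k).$$
We may assume
$$\frac{\Lambda k}d+\frac{L^5\ell k^3}{(\varepsilon n)^2}\le c_1,\tag{6}$$
since otherwise the zero graphon satisfies part (a).

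To *perturb at level $b$* means to add an independent $N(0,u^2b^2)$ variable to each coordinate. Only the final graphon is output.

**Step 1: degree reduction.** Let $\Delta_t=n/2^t$. Let $t_*$ be the largest $t\ge0$ with $\Delta_t\ge16d$, or $0$ if there is none. Put $\Delta=\Delta_{t_*}$, so that $\Delta<32d$.

Initially all vertices are active. In round $t=0,\dots,t_*-1$, each active vertex receives its number of active neighbours, perturbed at level $\sqrt{2\Delta_t}$. It remains active if this message is at most $\Delta_t/4$. Let $\bar A$ be $A$ with all edges at inactive vertices deleted.

**Step 2: random directions.** Draw a matrix $\Omega$ with $m$ columns and independent $N(0,1/m)$ entries. Let $H\in\mathbb R^{n\times m}$ be $F(A)\Omega$, perturbed at level $C_1\sqrt{kL^5\ell/n}$.

**Step 3: positions.** Each vertex $j$ receives $y_j$, which is row $j$ of $\bar AH$ perturbed at level $\sqrt{2\Delta}\max_l\|H_l\|$. Here $H_l$ is row $l$ of $H$.

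**Step 4: clustering.** Go through the radii $r=2^s/n$, for $0\le s\le\lceil3\log_2n\rceil$, in increasing order. At radius $r$, the candidates are the symbol *pass* and the points of the grid $(r/\sqrt m)\mathbb Z^m\cap[-n,n]^m$. Their scores are:

- $n/(6k)$ for *pass*;
- $0$ for a grid point within $4r$ of an accepted centre;
- $|\{j:\|y_j-c\|\le2r\}|$ for any other grid point $c$.

Run the exponential mechanism repeatedly with $\varepsilon_0=1/(u\sqrt k)$. If it selects a grid point, accept that point as a centre. If it selects *pass*, move to the next radius. Stop after the last radius or after $9k$ acceptances.

Assign each vertex $j$ to the centre nearest $y_j$, breaking ties by index. Use a single cluster if there are no centres. Let $n_a$ be the size of cluster $a$.

**Step 5: sizes.** Perturb $(n_a)$ at level $\sqrt2$. Let $\tilde n_a$ be the maximum of $n_0$ and the perturbed value.

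**Step 6: a second test.** Let $d_j(a)$ be the number of $\bar A$-neighbours of $j$ in cluster $a$. Each vertex $j$ receives
$$q_j=\Big(\sum_ad_j(a)^2/\tilde n_a\Big)^{1/2},$$
perturbed at level $2\sqrt{\Delta/n_0}$. It is *retained* if this message is at most $5\rho\sqrt n$. Let $\tilde A$ be $\bar A$ with all edges at non-retained vertices deleted.

**Step 7: densities.** Form the matrix with entries
$$\frac1{\sqrt{\tilde n_a\tilde n_b}}\sum_{j\in a,\ l\in b}\tilde A_{jl}.$$
Perturb it at level $96\rho\sqrt k$ and call the result $M$. Output the step graphon with block measures proportional to $\tilde n_a$ and values
$$\frac{M_{ab}+M_{ba}}{2\rho\sqrt{\tilde n_a\tilde n_b}},$$
clipped to $[0,1]$.

**Running time.** Only Step 4 needs comment. A ball of radius $2\sqrt m$ in $\mathbb R^m$ contains $e^{O(m)}=n^{O(1)}$ integer points, by a volume bound. They can be listed coordinate by coordinate. So we can list all candidates of positive score. The other candidates have equal weight, their number is known, and we can sample one of them by its lexicographic rank.

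### 4.2 Privacy

Call a noise variable *tame* if its absolute value is at most $3\sqrt\ell$ standard deviations. By (6), tame noise has absolute value at most $\Delta_t/8$ in Step 1 and at most $\rho\sqrt n$ in Step 6.

Fix arbitrary neighbours $A,A'$ differing at vertex $i$. Condition on $\Omega$ and on the standard Gaussians used for the messages to $i$ in Steps 1, 3 and 6. These variables are independent of the input. By Gaussian concentration and Proposition 4(b), both of the following hold outside an event of probability $\delta/2$:

- the noise in the messages to $i$ in Steps 1 and 6 is tame;
- $\|(F(A)-F(A'))\Omega\|_F$ is at most the level in Step 2.

Fix a conditioning with these properties.

Let the *transcript* consist of all messages to vertices other than $i$, together with $H$, the selections in Step 4, the perturbed sizes and $M$. The output is a function of the transcript.

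Given a prefix of the transcript, each vertex $j\ne i$ has the same activity status, position, cluster and retention status under both inputs, as far as these are defined. The state of $i$ is determined under each input, though the two states may differ. We check that each perturbation level bounds the distance between the two means.

- **Step 1.** If $i$ survives round $t$, it had at most $\Delta_t/4+\Delta_t/8\le\Delta_{t+1}$ active neighbours. So in round $t$, under either input, $i$ contributes to at most $\Delta_t$ other degrees. The two degree vectors on vertices other than $i$ differ by $\pm1$ in at most $2\Delta_t$ places. At the end, $i$ has degree at most $\Delta$ in both $\bar A$ and $\bar A'$.
- **Step 2.** The bound holds by the conditioning.
- **Step 3.** At most $2\Delta$ rows other than row $i$ differ, each by $\pm H_i$.
- **Steps 4 and 5.** Only $y_i$ differs. The scores differ by at most 1, and the size vectors by at most $\sqrt2$.
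- **Step 6.** For $j\ne i$, we have $|q_j-q_j'|\le(\bar A_{ji}+\bar A'_{ji})/\sqrt{n_0}$. The resulting vector has norm at most $2\sqrt{\Delta/n_0}$.
- **Step 7.** If $i$ is retained, then $q_i\le6\rho\sqrt n$. Deleting edges only lowers its neighbour counts. So $i$ contributes one row and one column, each of norm at most $q_i/\sqrt{n_0}\le24\rho\sqrt k$. All other contributions agree under the two inputs, so the distance is at most $96\rho\sqrt k$.

There are $O(L)$ Gaussian steps and at most $9k+O(L)$ selections. The total cost in (F3) is $O(L)/u^2\le\varepsilon^2/(16\ell)$. The conditional transcript laws are therefore $(\varepsilon,\delta/2)$-indistinguishable. Removing the conditioning proves $(\varepsilon,\delta)$-privacy.

### 4.3 Accuracy

The loss is at most 1, so we may discard events of probability $O(1/n)$. Fix a regular sample and put
$$\mathcal E=\|E\|_F^2+\Lambda kd\le2d^2.$$
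We may assume that all noise variables in Steps 1, 5, 6 and 7 are within $3\sqrt L$ standard deviations. By (R3), no vertex is deactivated, so $\bar A=A$.

**Positions.** Let $Y$ have rows $y_j$, and put $Y_0=Q_0F\Omega$. If $\Xi_2$ and $\Xi_3$ are the noise matrices of Steps 2 and 3, then
$$Y-Y_0=EF\Omega+NF\Omega+A\Xi_2+\Xi_3.$$
The squared norm of a centred isotropic Gaussian vector in $\mathbb R^m$ is within a factor 2 of its expectation, except with probability $n^{-5}$. Apply this to the rows of $F\Omega$, $EF\Omega$, $Y_0$, $\Xi_2$, $A\Xi_2$ and, given $H$, $\Xi_3$. Apply it also to all differences of two rows of $Y_0$.

Put $h=kL^7\ell^2/(\varepsilon^2n)$. Using Proposition 4(a), we obtain $\max_l\|H_l\|^2\lesssim h$ and
$$\|EF\Omega\|_F^2\lesssim\|E\|_F^2,\qquad\|NF\Omega\|_F^2\lesssim dkL^3,$$
$$\|A\Xi_2\|_F^2\lesssim ndh,\qquad\|\Xi_3\|_F^2\lesssim nmu^2dh\lesssim\Lambda kd.$$
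Hence
$$\|Y-Y_0\|_F^2\lesssim\mathcal E.\tag{7}$$

**Clusters.** Each selection has $e^{O(L^2)}$ candidates. By (F2) and (6), we may assume that every selection is within $O(u\sqrt kL^2)\le n/(24k)$ of optimal. Then every accepted centre has score at least $n/(8k)$. Whenever *pass* is selected, every grid point has score less than $n/(4k)$.

A centre accepted at radius $r$ is more than $4r$ from every other centre, earlier or later. So it receives all points within $2r$ of it. Thus $n_a\ge n/(8k)$ for each $a$. In particular there are at most $8k$ clusters, and *pass* is selected at every radius.

The rows of $Y_0$ in a block $V_b$ have a common value $\mu_b$, with $\|\mu_b\|\le\sqrt{2n}$. Let $v_b$ be the mean of $\|y_j-\mu_b\|^2$ over $V_b$. Let $r$ be the smallest radius with $r^2\ge2v_b$. It exists by (7), and $r^2\le8v_b+n^{-2}$.

By Markov's inequality, at least $n/(4k)$ points lie within $r$ of $\mu_b$. Some grid point $c$ also lies within $r$ of $\mu_b$. When *pass* was selected at radius $r$, the point $c$ must therefore have been within $4r$ of an accepted centre. So $\mu_b$ is within $5r$ of a centre. Summing over blocks and using (7) gives
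$$\sum_j\operatorname{dist}(y_j,\text{centres})^2\lesssim\mathcal E.$$

Let $\Pi$ project onto the vectors that are constant on each cluster, and put $R=I-\Pi$. We have shown that $\|RY\|_F^2\lesssim\mathcal E$, and so $\|RY_0\|_F^2\lesssim\mathcal E$ by (7). For any matrix $B$ with rows $B_j$,
$$\|RB\|_F^2=\sum_a\frac1{2n_a}\sum_{j,l\in a}\|B_j-B_l\|^2.$$
Since $\Omega$ preserves all squared distances between rows of $Q_0F$ up to a factor 2, it follows that $\|RQ_0F\|_F^2\lesssim\mathcal E$. Proposition 4(c) gives $\|RQ_0\|_F^2\lesssim\mathcal E$. Therefore
$$\|Q-\Pi Q\Pi\|_F^2\le4\|RQ\|_F^2\lesssim\mathcal E.\tag{8}$$

**Densities.** The noisy sizes satisfy $|n_a/\tilde n_a-1|\le\gamma$, where
$$\gamma\lesssim u\sqrt L\,k/n\lesssim\Lambda k/d.$$
By (6) we may take $\gamma\le1/2$. With $e_j$ the $j$th coordinate vector,
$$q_j\le\sqrt2\,\|\Pi Ae_j\|\le\sqrt2\,\big(\rho\sqrt n+\|\Pi Ne_j\|\big).$$
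A non-retained vertex has $q_j\ge4\rho\sqrt n$, and hence $\|\Pi Ne_j\|^2\ge\rho^2n$. If there are $z$ such vertices, then
$$z\rho^2n\le\|\Pi N\|_F^2\lesssim kd.$$

Let $K$ be the coordinate projector onto the retained vertices, so that $\tilde A=KAK$. Then
$$\|\Pi\tilde A\Pi-\Pi Q\Pi\|_F^2\lesssim\|\Pi KNK\Pi\|_F^2+\|KQK-Q\|_F^2\lesssim kd+z\rho^2n\lesssim kd.\tag{9}$$

Consider the $n\times n$ matrix equal to $M_{ab}/\sqrt{\tilde n_a\tilde n_b}$ on the cluster pair $(a,b)$. It equals $\Gamma\Pi\tilde A\Pi\Gamma$ plus noise, where $\Gamma$ is diagonal with entry $n_a/\tilde n_a$ on cluster $a$.

The noise has squared Frobenius norm $\lesssim u^2L\rho^2k^3$. By (8) and (9), $\|\Pi\tilde A\Pi\|_F\lesssim d$, so the factors $\Gamma$ add squared error $\lesssim\gamma^2d^2$. Symmetrizing and clipping to $[0,\rho]$ do not increase the distance to $Q$. Finally, the output block measures are within total variation $O(\gamma)$ of $(n_a/n)$, which costs $O(\gamma)$ in $\delta_2^2$. Altogether,
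$$\delta_2(\hat W,Q/\rho)^2\lesssim\frac{\|E\|_F^2}{d^2}+\frac{\Lambda k}d+\frac{u^2Lk^3}{n^2}.$$
Taking expectations and using (2) proves Theorem 1(a).

### 4.4 Part (b)

We may assume that $\varepsilon n$ exceeds a large constant. Choose a uniformly random ordered sample of $n'=\lfloor\varepsilon n/2\rfloor$ distinct vertices. Run the algorithm of part (a), with privacy parameters $(1,\delta)$, on the induced graph. This graph has law $G_{n'}(\rho W)$, so the risk bound follows from part (a) and (1).

For privacy, let $q=n'/n$ and fix an output event. Let $p_1,p_1'$ be its probabilities under the two inputs given that the rewired vertex $i$ is sampled. Let $p_0$ be the common probability given that $i$ is not sampled.

Replacing $i$ by a random unsampled vertex is a rewiring of the induced graph. Hence $p_1\le e\min(p_0,p_1')+\delta$, and
$$(1-q)p_0+qp_1\le\big(1+q(e-1)\big)\big((1-q)p_0+qp_1'\big)+\delta.$$
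Since $q(e-1)\le\varepsilon$, the proof is complete. ∎

## 5. Proof of Theorem 2

We first obtain a purely private estimator for dense graphs. We then reduce the sparse problem to a small dense one.

**Lemma 7.** For graphs on $s$ vertices with $\rho=1$, there is a polynomial-time, purely 1-node-private estimator with $O(k)$ blocks and risk
$$\lesssim\eta_k^2+\sqrt{k/s}+k^7(\log s)^{12}/s.$$

*Proof.* Assume $k\le s$, since otherwise the bound is trivial. Describe the output of Theorem 1(a) by $9k-1$ breakpoints and a symmetric $9k\times9k$ array of values. Round all of these to multiples of $s^{-2}$. The rounding error is negligible, and the descriptions form a product set $\mathcal O$ with $\log|\mathcal O|\lesssim k^2\log s$.

We use a standard mixing argument. Run the algorithm with $\varepsilon=1$ and $\delta=1/(s|\mathcal O|)$. With probability $1/s$, replace its output by a uniform element of $\mathcal O$. If a description has probabilities $p,p'$ under neighbouring inputs before mixing, then $p\le ep'+\delta$, and so
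$$(1-1/s)p+\delta\le e\big((1-1/s)p'+\delta\big).$$
This is pure 1-privacy. The risk bound follows from (1) and $\log(s/\delta)\lesssim k^2\log s$. ∎

We may assume that $k^4/(\varepsilon^2n)^{1/9}$ is smaller than a small absolute constant. In particular, (R1) holds with probability $1-O(1/n)$.

**The algorithm.** For symmetric $M\in[0,\rho]^{n\times n}$, define
$$g_A(M)=\max\Big\{\sum_{ij}c_{ij}:\ c=c^\top,\ \ 0\le c_{ij}\le A_{ij}M_{ij},\ \ \sum_jc_{ij}\le10\rho d\text{ for all }i\Big\}.$$
This function is concave in $M$. It equals $\langle A,M\rangle$ if all degrees are at most $10d$. Deleting the edges at one vertex decreases it by an amount in $[0,20\rho d]$.

Let $\tau=C_2\sqrt d$, for a large absolute constant $C_2$. Let $\hat M$ minimize
$$\Psi_A(M)=\|M\|_F^2-2g_A(M)+2\tau\|M\|_*$$
over symmetric $M\in[0,\rho]^{n\times n}$. Let $U$ be the step graphon of $\hat M/\rho$, and put $s=\lfloor(\varepsilon\sqrt n/40)^{1/2}\rfloor$. Draw a dense graph from $G_s(U)$, and apply Lemma 7 to it with parameter $2k$.

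**Privacy.** For neighbours $A,A'$ we have $|\Psi_A-\Psi_{A'}|\le40\rho d$ everywhere. Strong convexity gives
$$\|\hat M-\hat M'\|_F^2\le\Psi_A(\hat M')-\Psi_A(\hat M)\le80\rho d.$$
Hence $\beta:=\|U-U'\|_1\le\|U-U'\|_2\le9/\sqrt n$.

Fix an output event, and let $p(G)$ be its probability when the estimator of Lemma 7 receives $G$. Pass from $G_s(U)$ to $G_s(U')$ by changing the graphon used for one vertex pair at a time.

Consider the change at a pair $\{a,b\}$. Couple the two graphs $G,G'$ by using the same latent positions and the same uniform variable for each pair. They can differ only at $ab$. They do so with probability $\beta$, independently of the graph induced on the other $s-2$ vertices.

Condition on that induced graph. Any two completions are related by two rewirings, so all values of $p$ on completions lie within a factor $e^2$ of one another. Therefore
$$\mathbb E\,p(G)\le(1+e^2\beta)\,\mathbb E\,p(G').$$
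Multiplying over all pairs gives a factor of at most $\exp(e^2\beta s^2/2)\le e^\varepsilon$.

**Accuracy.** A vertex has degree above $10d$ with probability at most $e^{-10d}$. By Markov's inequality, with probability at least $1-1/d$ there are at most $n/d$ such vertices. Delete their edges to obtain $A^\circ$. Then
$$0\le g_A(M)-\langle A^\circ,M\rangle\le20d\quad\text{for all feasible }M.$$
By (F1) we may also assume $\|A^\circ-Q\|\le\tau$. The discarded events contribute $O(1/d)$ to the risk.

Put $B=\hat M-Q_0$. The inequality $\Psi_A(\hat M)\le\Psi_A(Q_0)$ gives
$$\|\hat M-Q\|_F^2\le\|E\|_F^2+2\tau\big(\|B\|_*+\|Q_0\|_*-\|\hat M\|_*\big)+40d.$$
Let $R_0$ project onto the kernel of $Q_0$. Put $B_2=R_0BR_0$ and $B_1=B-B_2$. Then $\operatorname{rank}B_1\le2k$, $\|B_1\|_F\le\|B\|_F$, and
$$\|\hat M\|_*\ge\|Q_0\|_*+\|B_2\|_*-\|B_1\|_*.$$
So the bracket above is at most $2\|B_1\|_*\le2\sqrt{2k}\,\|B\|_F$. Since $\|B\|_F\le\|\hat M-Q\|_F+\|E\|_F$, it follows that
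$$\|\hat M-Q_0\|_F^2+\|\hat M-Q\|_F^2\lesssim\|E\|_F^2+kd.$$

By (R1), $\eta_{2k}(U)\le\|\hat M-Q_0\|_F/d$. Lemma 7, (1), (2) and the triangle inequality now bound the risk by a constant times
$$\eta_k^2+\frac kd+\min\Big\{1,\ \sqrt{\frac ks}+\frac{k^7(\log s)^{12}}s\Big\}.$$
Using $\min(1,x)\le\sqrt x$, the last term is
$$\lesssim k^{7/2}(\log s)^6/\sqrt s\lesssim k^4s^{-4/9}\lesssim k^4(\varepsilon^2n)^{-1/9}.\qquad∎$$

## 6. Proof of Theorem 3

We first construct a family of block models whose labelling can be recovered from an unlabelled estimate. We then apply a score attack.

### 6.1 A rigid family

**Lemma 8.** For large $k$ there is a symmetric $C\in\{0,1\}^{k\times k}$ with the following property. Let $I_0=[0.2,0.4]$ and $I_1=[0.6,0.8]$. Any two symmetric matrices $B,B'$ with $B_{ab},B'_{ab}\in I_{C_{ab}}$ for all $a,b$ satisfy
$$\sum_{a\ne b}(B_{ab}-B'_{ab})^2\lesssim k^2\,\delta_2(B,B')^2.$$

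*Proof.* Choose $C$ uniformly at random. Let $\phi:[k]\to[k]$ be a map, not necessarily injective, that moves exactly $v\ge1$ points. It moves at least $v(k-2)/2$ unordered pairs of distinct points, namely all $\{a,b\}$ with $\phi(a)\ne a$ and $b\notin\{a,\phi(a)\}$.

Join each moved pair to its image whenever the image is also a moved pair. This graph has no loops and has out-degree at most 1, so it is 3-colourable. We thus obtain a set $\mathcal I$ of at least $v(k-2)/6$ pairs whose images all lie outside $\mathcal I$.

Condition on the entries of $C$ outside $\mathcal I$. The number of pairs in $\mathcal I$ with $C_{ab}\ne C_{\phi(a)\phi(b)}$ is then binomial with success probability $1/2$. It is at least $v(k-2)/24$, except with probability $e^{-v(k-2)/48}$. At most $k^{2v}$ maps move exactly $v$ points. By a union bound, some $C$ has this many mismatches for every $\phi$.

For an optimal coupling of the blocks, given by a doubly stochastic matrix $S$,
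$$k^2\delta_2(B,B')^2=\sum_{a,b,a',b'}S_{aa'}S_{bb'}(B_{ab}-B'_{a'b'})^2.$$
Draw each $\phi(a)$ independently from row $a$ of $S$. Some outcome satisfies
$$\sum_{a\ne b}(B_{ab}-B'_{\phi(a)\phi(b)})^2\le k^2\delta_2(B,B')^2.$$
Each mismatch contributes at least $0.04$. So if this $\phi$ moves $v$ points, then $vk\lesssim k^2\delta_2(B,B')^2$. Replacing $\phi$ by the identity changes at most $2vk$ terms, each by at most 1. ∎

### 6.2 The score attack

Fix a $C^1$ density on an interval of length $0.2$ that vanishes at the endpoints and has finite Fisher information $I_*$. A squared cosine will do.

**Lemma 9.** Let $\theta_1,\dots,\theta_M$ be independent, each with a translate of this density supported in $[0.2,0.8]$. Suppose $n$ users hold bits that are independent given $\theta$. Each bit is $\mathrm{Bernoulli}(\pi\theta_e)$ for a specified index $e$, where $0<\pi\le1$, and each index has at most $h$ bits.

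Suppose $\hat\theta\in[0,1]^M$ is $(\varepsilon,\delta)$-private with respect to changing one user's bits. If $\delta h$ is below a small absolute constant, then
$$r:=\frac1M\,\mathbb E\|\hat\theta-\theta\|^2\gtrsim\min\Big\{1,\ \frac M{\varepsilon^2n\pi h}\Big\}.$$

*Proof.* The score of a bit $X$ with index $e$ is
$$\sigma_X=\frac{X-\pi\theta_e}{\theta_e(1-\pi\theta_e)}.$$
Given $\theta$, it has mean 0, variance $O(\pi)$ and magnitude $O(1)$. Put
$$Z_j=\sum_{X\text{ held by }j}\big(\hat\theta_{e(X)}-\theta_{e(X)}\big)\sigma_X.$$
Differentiating the likelihood, and then integrating by parts against the prior, gives
$$\sum_j\mathbb EZ_j=\sum_e\mathbb E\,\partial_{\theta_e}\mathbb E[\hat\theta_e\mid\theta]\ge M\big(1-\sqrt{I_*r}\big).$$
So either $r\ge1/(4I_*)$ and we are done, or this sum is at least $M/2$.

Define $Z_j'$ in the same way as $Z_j$, but compute $\hat\theta$ from an independent copy of user $j$'s bits, given $\theta$. That estimate is conditionally independent of the scores in $Z_j'$. Hence
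$$\mathbb EZ_j'=0,\qquad\sum_j\mathbb E(Z_j')^2\lesssim\pi hMr.$$
If user $j$ holds $h_j$ bits, then $|Z_j|,|Z_j'|\lesssim h_j$. Applying privacy to the positive and negative parts gives
$$\mathbb EZ_j\le(e^\varepsilon-1)\,\mathbb E|Z_j'|+O(\delta h_j).$$
Sum over $j$, and use Cauchy–Schwarz and $\sum_jh_j\le hM$:
$$M/2\le O\big(\varepsilon\sqrt{n\pi hMr}\big)+O(\delta hM).$$
The last term is at most $M/4$, and the claim follows. ∎

### 6.3 Completing the proof

Use the family of Lemma 8, with the diagonal entries fixed. Give its $M=\binom k2$ off-diagonal parameters the prior of Lemma 9. From $\hat W$, compute a member $\hat B$ of the family that is nearest in $\delta_2$. Then $\delta_2(\hat B,B)\le2\delta_2(\hat W,B)$, so
$$\frac1M\sum_{a<b}(\hat B_{ab}-B_{ab})^2\lesssim\delta_2(\hat W,B)^2.\tag{10}$$
With probability at least $1/2$, each of the $k$ labels is given to at most $2n/k$ vertices. Condition on such a labelling.

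**Part (a).** Take $W=B$. Assign the indicator of each potential edge to its larger endpoint. Changing one user's bits is then a rewiring. Edges inside a block have a known law and count as internal randomness. Apply Lemma 9 with $\pi=\rho$ and $h=4n^2/k^2$. Together with (10), this gives average risk
$$\gtrsim\min\Big\{1,\ \frac{k^4}{\varepsilon^2n^2d}\Big\}.$$

**Part (b).** Give a vertex with label $a$ a vector $\zeta\in[0,1]^k$. Its coordinates are independent, and $\zeta_b$ is the mean of $t$ independent $\mathrm{Bernoulli}(B_{ab})$ bits. On this finite probability space define the graphon
$$W\big((a,\zeta),(b,\zeta')\big)=(\zeta_b+\zeta'_a)/2.$$
Then $\eta_k(W)^2\le\|W-B\|_2^2\le1/(8t)$.

The bits of a vertex affect only the edges at that vertex. So the estimator is private with respect to these bits. Apply Lemma 9 with $\pi=1$ and $h=4tn/k$. By (10),
$$\mathbb E\,\delta_2(\hat W,B)^2\gtrsim\min\Big\{1,\ \frac{k^3}{t\varepsilon^2n^2}\Big\}.$$
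Finally, $\delta_2(\hat W,W)^2\ge\frac12\delta_2(\hat W,B)^2-1/(8t)$.

In both parts $\delta h\le4/n$, so Lemma 9 applies. A lower bound on the average risk gives the same lower bound for some member of the family. ∎
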